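\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\jet}[1]{\langle#1\rangle}
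\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.3em}
\title{Harnack inequalities for the Yamabe equation\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine in every dimension whether Schoen's Harnack inequality for the
Yamabe equation holds for general smooth metrics. The inequality
$\sup u\cdot\inf u\le C$ holds exactly for $3\le n\le24$. For
$25\le n\le29$ it is replaced by $(\sup u)^{(34-n)/(n-2)}\inf u\le C$, and
this exponent is optimal. For $n\ge30$, a positive lower bound for a solution
implies no upper bound at all. The estimates allow an arbitrary closed singular
set of zero capacity, and give the critical upper bound near every such set
for $n\le29$.

\medskip
\noindent\emph{Keywords.} Yamabe equation, Harnack inequality, singular sets,
critical dimensions.

\medskip
\noindent\emph{MSC (2020).} Primary 35J61. Secondary 35B44, 35B45, 53C21.
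\end{abstract}

\section{Introduction}

Fix $n\ge3$ and a smooth Riemannian metric $g$ on $\overline{B_3}$, where
$B_r=\{x\in\R^n:|x|<r\}$. This paper concerns a priori estimates for positive
solutions of the Yamabe equation
\begin{equation}\label{eq:main}
 -L_gu=n(n-2)u^{\frac{n+2}{n-2}},\qquad
 L_g=\Delta_g-c_nR_g,\qquad c_n=\frac{n-2}{4(n-1)},
\end{equation}
where $R_g$ denotes scalar curvature. No boundary condition or energy bound
is imposed.

For locally conformally flat metrics, Schoen \cite{Schoen} proved the Harnack
inequality
\begin{equation}\label{eq:schoen}
 \sup_{B_1}u\cdot\inf_{B_2}u\le C.
\end{equation}
It gives a universal local bound for the volume of $u^{4/(n-2)}g$.
Li--Zhang \cite{LiZhang} proved \eqref{eq:schoen} for general metrics in
dimensions three and four; see also Li--Zhu \cite{LiZhu}. In dimension five,
Bahoura \cite{Bahoura} obtained it with $(\sup u)^{1/7}$ in place of $\sup u$.
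To our knowledge, the range of validity of \eqref{eq:schoen} for general
metrics has remained open.

Two different dimension thresholds are known for \eqref{eq:main}. On closed
manifolds other than the round sphere, Khuri--Marques--Schoen \cite{KMS}
proved compactness for $n\le24$, given the positive mass theorem. Compactness
fails for $n\ge25$ by Brendle \cite{Brendle} and Brendle--Marques \cite{BM},
and Gong--Li \cite{GL} showed that even the volume can then be unbounded.

At an isolated singularity, the critical upper bound $u\le C|x|^{-(n-2)/2}$
is due to Caffarelli--Gidas--Spruck \cite{CGS} for the flat metric, and
Chen--Lin \cite{ChenLin} extended it to singular sets of zero capacity. For
general metrics and isolated singularities, it was proved by Marques
\cite{Marques} for $n\le5$, by Xiong--Zhang \cite{XZ} for $n=6$, and by Han
et~al.~\cite{HJWXZ1} for $n\le29$. It fails for $n\ge30$ \cite{HJWXZ2}. Liao
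\cite{Liao1,Liao2} found the corresponding thresholds for the scalar-flat
boundary equation.

We show that the Harnack inequality changes its form at both thresholds. Put
\[
 \theta_n=1\quad\text{for }3\le n\le24,\qquad
 \theta_n=\frac{34-n}{n-2}\quad\text{for }25\le n\le29.
\]
A constant is called \emph{universal} if it depends only on $n$, the
ellipticity of $g$, and bounds for finitely many derivatives of $g$.

\begin{theorem}\label{thm:harnack}
Let $3\le n\le29$. There is a universal $C$ such that every positive smooth
solution of \eqref{eq:main} in $B_3$ satisfies
\begin{equation}\label{eq:harnack}
 \Bigl(\sup_{B_1}u\Bigr)^{\theta_n}\inf_{B_2}u\le C.
\end{equation}
For $n\le24$, it also satisfies $\int_{B_1}u^{2n/(n-2)}\dd V_g\le C$.
\end{theorem}

Neither the exponents nor the dimension ranges can be improved.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item Let $25\le n\le29$, and let $\Phi$ be a positive nondecreasing function
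with $s^{-\theta_n}\Phi(s)\to\infty$ as $s\to\infty$. There are a smooth
metric $g$ on $\overline{B_3}$ and positive smooth solutions $u_j$ of
\eqref{eq:main} with
\[
 \Phi\Bigl(\sup_{B_1}u_j\Bigr)\inf_{B_3}u_j\longrightarrow\infty.
\]
\item Let $n\ge30$. There are a smooth metric $g$ on $\overline{B_3}$ and
positive smooth solutions $u_j$ of \eqref{eq:main} with
\[
 \inf_{B_3}u_j\ge c>0,\qquad \sup_{B_1}u_j\longrightarrow\infty.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:harnack} follows from the case $\Sigma=\varnothing$ of an
estimate for singular solutions.

\begin{theorem}\label{thm:singular}
Let $3\le n\le29$, and let $\Sigma\subset B_3$ be relatively closed with zero
Newtonian capacity. Every positive smooth solution of \eqref{eq:main} in
$B_3\setminus\Sigma$ has $\iota:=\inf_{B_2\setminus\Sigma}u>0$, and
\begin{equation}\label{eq:singular}
 u(x)\le C\Bigl(\dist(x,\Sigma\cup\partial B_2)^{-\frac{n-2}2}
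        +\iota^{-1/\theta_n}\Bigr)
 \quad\text{for }x\in B_1\setminus\Sigma.
\end{equation}
The constant $C$ is universal. In particular, it is independent of $\Sigma$
and $u$.
\end{theorem}

For $\Sigma=\{0\}$ this contains \cite[Theorem 1.2]{HJWXZ1}. For general
$\Sigma$ it applies to every solution of the positive singular Yamabe problem.

\begin{corollary}\label{cor:complete}
Let $(M,g)$ be a closed connected manifold of dimension $3\le n\le29$, and let
$\Sigma\subsetneq M$ be nonempty and closed. If $u^{4/(n-2)}g$ is complete on
$M\setminus\Sigma$ and has constant positive scalar curvature, then
$u\le C\dist_g(\cdot,\Sigma)^{-(n-2)/2}$ for some $C$.
\end{corollary}

The proof compares two contributions to the dilation balance of a bubble of
scale $\eps$. One is a quadratic form in the metric jets. The other has a fixed
sign and size at least $\eps^{(n-2)/2}\inf u$. This comparison comes from
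\cite{HJWXZ1}, and we follow \cite{Liao1} in expressing it as a coercivity
criterion. In place of the adjoint function used in those papers, we separate
the bubble from the rest of the solution by taking the minimal solution of an
auxiliary equation. All other bubbles and singularities then act through one
nonnegative, compactly supported source, and energy estimates suffice.

Positivity of the quadratic form is due to \cite{KMS} for $n\le24$, and is
proved through degree six for $n\le29$ in \cite{HJWXZ1}. For $25\le n\le29$ we
need it through degree seven. The uncontrolled terms then have size
$\eps^{16}$, which produces $\theta_n$. We give a direct proof of all the
cases used, which can be checked by hand. The first indefinite degrees agree
with the sharp Weyl vanishing orders of Gong--Li--Matos \cite{GLM}.

Theorem~\ref{thm:sharp} uses metric perturbations of the type introduced in
\cite{Brendle,BM}, and part (ii) is a smooth counterpart of the examples in
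\cite{HJWXZ2}. To reach the exact exponent in (i), we balance the metric term
against the background solution at the same order.

\begin{remark}
For smooth solutions and $n\le24$, one may expect a second proof of
\eqref{eq:schoen} by localizing the proof in \cite{KMS} that blow-up points are
isolated and simple. That route is not available for $n\ge25$ or in the
presence of $\Sigma$.
\end{remark}

Theorems~\ref{thm:harnack} and \ref{thm:singular} and
Corollary~\ref{cor:complete} are proved in Section~\ref{sec:upper}, and
Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. The appendix treats three
quadratic forms in one variable.

\section{The Harnack inequalities}\label{sec:upper}

Throughout the paper, $r=|x|$ and
\[
 \alpha=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad f(s)=n(n-2)s_+^p.
\]
The bubble, its dilates and its dilation field are
\[
 U=(1+r^2)^{-\alpha},\qquad U_\lambda=\lambda^{-\alpha}U(\cdot/\lambda),\qquad
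 Z=-\partial_\lambda U_\lambda|_{\lambda=1}=\alpha\frac{1-r^2}{1+r^2}U.
\]
The operator $\cA=-\Delta-f'(U)$ is Fredholm from $\mathcal D^{1,2}(\R^n)$ to
its dual, with kernel $\Span\{Z,\partial_1U,\ldots,\partial_nU\}$ \cite{BE}. It
is coercive on functions with no spherical harmonics of degree zero or one. A
kernel element is determined by its value and gradient at zero. By Hardy's
inequality, the dual norm of a function $E$ is at most $C\|rE\|_2$.

In this section $n\le29$, except in Lemma~\ref{lem:sectors}. Set
\[
 (d,\kappa)=(\lfloor\alpha\rfloor,n-2)\quad\text{for }n\le24,\qquad
 (d,\kappa)=(7,16)\quad\text{for }25\le n\le29.
\]
Then $\kappa=\alpha(1+\theta_n)\le\min(n-2,2d+2)$ and $d+1\ne\alpha$.

\subsection{A geometric criterion for the estimates}

Call a symmetric tensor $h$ \emph{normalized} if $\tr h=0$ and $h(x)x=0$. For
$g=e^h$, we then have $\dd V_g=\dd x$, and $\Delta_g=\Delta$ on radial
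functions. Write
\[
 \jet h=|h|+r|\partial h|+r^2|\partial^2h|,\qquad
 \|h\|^2=\int r^{-2}\jet h^2U^2\dd x.
\]
For $|h|\le1$, the expansion in \cite[Proposition 26]{Brendle} gives
\begin{equation}\label{eq:curvature}
\begin{gathered}
 R_g=S_1(h)+S_2(h)+O(r^{-2}\jet h^3),\qquad
 S_1(h)=\partial_i\partial_jh_{ij},\\
 S_2(h)=-\tfrac14|\partial h|^2+\tfrac12|\diver h|^2
        -\partial_i(h_{il}\partial_jh_{jl}).
\end{gathered}
\end{equation}
On each sphere, $r^2S_1(h)$ is the double divergence of a trace-free tensor.
It therefore has no spherical harmonics of degree zero or one. If
$\|h\|<\infty$, there is a unique $\psi_h\in\mathcal D^{1,2}$ without such
harmonics satisfying
\begin{equation}\label{eq:correction}
 \cA\psi_h=-c_nS_1(h)U,\qquad \|\nabla\psi_h\|_2\le C\|h\|.
\end{equation}
The \emph{dilation form} is
\begin{equation}\label{eq:form}
 \cQ(h)=\int_{\R^n}\Bigl(c_nS_2(h)U+c_nS_1(h)\psi_h
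                  -\tfrac12f''(U)\psi_h^2\Bigr)Z\dd x.
\end{equation}
It is a quadratic form with $|\cQ(h)|\le C\|h\|^2$.

Let $\mathcal V$ be the space of sums $H=\sum_{j=2}^dH_j$, where $H_j$ is a
normalized homogeneous polynomial tensor of degree $j$. For $R\ge4$, put
\[
 |H|_R^2=\sum_{j<\alpha}|H_j|^2+|H_\alpha|^2\log R.
\]
Here $|H_j|$ is a fixed coefficient norm, and the last term is present only
when $d=\alpha\ge2$. Let $\chi_R=\chi_1(\cdot/R)$ be a radial cutoff, equal to
one on $B_{R/4}$ and supported in $B_{R/2}$. Then $\|\chi_RH\|\le C|H|_R$.

\begin{proposition}\label{prop:criterion}
Suppose that there is $c>0$ such that
\begin{equation}\label{eq:coercive}
 \cQ(\chi_RH)\ge c|H|_R^2
 \quad\text{for all }H\in\mathcal V\text{ and all large }R.
\end{equation}
Then Theorem~\ref{thm:singular} holds in dimension $n$.
\end{proposition}

We prepare the proof by selecting a blow-up sequence. Let $u$ be as in
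Theorem~\ref{thm:singular}, and take $A>c_n\sup|R_g|$. Then $u$ is a positive
supersolution of $-\Delta_g+A$ outside $\Sigma$. Closed sets of zero capacity
are removable for such functions: divide by a positive solution and apply
\cite[Chapter 7]{HKM}. Hence $u$ extends to a locally integrable, lower
semicontinuous supersolution, and $\iota>0$. Since $\Sigma$ has measure zero
and $(-\Delta_g+A)u$ is a nonnegative measure,
\begin{equation}\label{eq:super}
 -L_gu\ge f(u)\quad\text{in }\mathcal D'(B_3).
\end{equation}
This is all that we use about the behavior of $u$ near $\Sigma$.

Suppose that \eqref{eq:singular} fails with constant $k$ for data
$g_k,\Sigma_k,u_k,x_k$, where the metrics have uniform bounds. Put
$\rho_k=\dist(x_k,\Sigma_k\cup\partial B_2)$, and maximize
$(\rho_k/4-|x-x_k|)^\alpha u_k(x)$ over $B_{\rho_k/4}(x_k)\subset B_{3/2}$. The
height of $u_k$ at the maximizing point is at least $u_k(x_k)$. Since
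$\rho_k^\alpha u_k(x_k)\to\infty$, rescaling at that point gives an entire
positive solution in the limit. It is a bubble by \cite{CGS}. We move the
center to the local maximum of $u_k$ corresponding to the maximum of the
bubble, and denote the height there by $\eps_k^{-\alpha}$. Then $\eps_k\to0$
and $\iota_k\eps_k^{-\alpha\theta_n}\to\infty$.

At this center use conformal normal coordinates with determinant one
\cite{Gunther}. The conformal factor has value one and zero gradient at the
center. The coordinate radius and the $C^{n+3}$ bounds are uniform; see also
\cite[Section 2]{HJWXZ1}. Rescale by $\eps_k$ and drop the index. We obtain a
metric $g=e^h$, with $h$ normalized, and a function $v$ satisfying
\eqref{eq:super} on a ball of radius $c/\eps$. On each fixed ball, $v$ is
eventually a classical solution, and
\begin{equation}\label{eq:normalization}
 v(0)=1,\qquad\nabla v(0)=0,\qquad v\to U\quad\text{in }C^2_{\rm loc}(\R^n).
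\end{equation}
On the whole ball, $v\ge m:=c\eps^\alpha\iota$, and $\eps^\kappa=o(m)$. Choose
$\delta\to0$ so slowly that $R=\delta/\eps\to\infty$ and
\begin{equation}\label{eq:small}
 \eps^{2d+2}+R^{2-n}=o(m).
\end{equation}
If $H\in\mathcal V$ is the Taylor polynomial of $h$ of degree $d$, then
\begin{equation}\label{eq:taylor}
 \jet h\le C(\eps r)^2\le C\delta^2,\qquad
 \jet{h-H}\le C(\eps r)^{d+1}\quad\text{on }B_R.
\end{equation}

There is no upper bound for $v$ on $B_R$. The next lemma replaces it by a
function that is bounded by a single bubble.

\begin{lemma}\label{lem:minimal}
There is a fixed $K\ge2$ such that, for large indices, the equation
\begin{equation}\label{eq:W}
 -L_gW=f(W)+F\quad\text{in }B_R,\qquad F=\bigl(f(v)-f(W)\bigr)\one_{B_K},
\end{equation}
has a solution with $0\le W\le CU$ and $W\to U$ locally uniformly. The
difference $\varphi=v-W$ satisfies
\begin{equation}\label{eq:phi}
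 \varphi\ge\frac m2,\qquad \|\varphi\|_{C^1(B_K)}\le C\varphi(0),\qquad
 \int FZ=-(c_K+o(1))\varphi(0),
\end{equation}
where $c_K>0$.
\end{lemma}

\begin{proof}
After $B_R$ is rescaled to the unit ball, the metrics converge in $C^2$ to the
Euclidean metric. Thus $-L_g$ satisfies the minimum principle on $B_R$, and
its Dirichlet Green function obeys $0<G(x,y)\le C|x-y|^{2-n}$. The
$L_g$-harmonic function $\varphi_0$ with boundary value one tends uniformly to
one. Apply the minimum principle to $v-G[\min(f(v),i)]-m\varphi_0$ and let
$i\to\infty$. This gives
\begin{equation}\label{eq:riesz}
 v\ge G[f(v)]+m/2.
\end{equation}
Since $\int|x-y|^{2-n}(1+|y|)^{-n-1}\dd y\le CU(x)$, there is $C_0$,
independent of $K$, with
\begin{equation}\label{eq:potential}
 G[f(U)]\le C_0U,\qquad G[f(U)\one_{r\ge K}]\le C_0K^{-1}U.
\end{equation}
We take $C_0$ so that the same bounds hold for the Newtonian potential on
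$\R^n$.

Define $W_0=0$ and
\[
 W_{i+1}=G\bigl[f(v)\one_{r<K}+f(W_i)\one_{r\ge K}\bigr].
\]
The sequence is nondecreasing, and $W_i\le v-m/2$ by \eqref{eq:riesz} and
induction. Put $A_0=2^{p+1}C_0$ and choose $K$ with $A_0^pC_0/K\le A_0/2$.
Eventually $v\le2U$ on $B_K$, and then \eqref{eq:potential} gives $W_i\le A_0U$
for all $i$. The limit $W$ solves \eqref{eq:W}, and $\varphi\ge m/2$.

By elliptic estimates, a subsequence of the functions $\varphi$ converges
locally in $C^1$. Its limit satisfies
\[
 0\le\varphi_\infty\le U,\qquad
 -\Delta\varphi_\infty\le f'(U)\varphi_\infty\one_{r\ge K}.
\]
Hence $\sup\varphi_\infty/U\le pC_0K^{-1}\sup\varphi_\infty/U$. Taking
$K>pC_0$, we get $\varphi_\infty=0$, so $W\to U$.

On $B_{2K}$ we have $-L_g\varphi=(f(v)-f(W))\one_{r\ge K}=b\varphi$ with
$0\le b\le C$. The linear Harnack inequality and $W^{2,q}$ estimates show that
$\varphi/\varphi(0)$ is precompact in $C^1(\overline{B_K})$. Each limit is
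harmonic in $B_K$ and equals one at zero. Since $F=(f'(U)+o(1))\varphi$ on $B_K$
and $f'(U)Z$ is radial, the mean value property gives
\[
 \frac1{\varphi(0)}\int FZ\longrightarrow\int_{B_K}f'(U)Z
 =-\int_{\partial B_K}\partial_rZ=:-c_K.
\]
Finally, $c_K\to c_*:=2\alpha^2|\Sph^{n-1}|>0$ as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Suppose that the estimate fails, and take the sequence above. Write
\[
 \chi=\chi_R,\qquad \hat h=\chi H,\qquad \psi=\psi_{\hat h},\qquad
 w=\chi(W-U),\qquad \eta^2=|H|_R^2+\varphi(0).
\]
Then $\eta\to0$ and $\eta^2\ge m/2$. By \eqref{eq:small} and
\eqref{eq:taylor}, with norms taken over $B_R$,
\begin{equation}\label{eq:metric-error}
 \|\hat h\|\le C\eta,\qquad
 \|h-\hat h\|^2\le C(\eps^{2d+2}+R^{2-n})=o(\eta^2).
\end{equation}
Together with \eqref{eq:curvature}, this gives
\begin{equation}\label{eq:linear-error}
 \|r(R_g-S_1(\hat h))U\|_{L^2(B_R)}+\|r(1-\chi)R_gU\|_{L^2(B_R)}=o(\eta).
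\end{equation}

\emph{Step 1. The equation for $w$.}
Put $\cN=f(W)-f(U)-f'(U)(W-U)$. Since $\Delta_gU=\Delta U$,
\begin{equation}\label{eq:w}
 -\Delta_gw-f'(U)w=\chi\cN+F-c_n\chi R_gU-c_nR_gw+E.
\end{equation}
The cutoff error $E$ is supported in $R/4\le r\le R/2$. Interior estimates for
\eqref{eq:W} give $|\nabla W|\le CR^{1-n}$ there, so $|E|\le CR^{-n}$.

The ratio $\vartheta=|W-U|/U$ is bounded on $B_R$ and tends to zero locally.
Hence $\|U^{p-1}\vartheta\|_{L^{n/2}(B_R)}\to0$. Taylor expansion of $s^p$ at
$s=1$, on the interval $[0,A_0]$, gives
\begin{equation}\label{eq:nonlinear}
 |\cN|\le CU^{p-1}\vartheta|W-U|,\qquad
 \bigl|\cN-\tfrac12f''(U)(W-U)^2\bigr|\le CU^{p-2}\vartheta(W-U)^2.
\end{equation}

\emph{Step 2. Identification of $w$.}
Let $\sigma=\eta+\|\nabla w\|_2$. We estimate the terms of \eqref{eq:w} in the
dual of $\mathcal D^{1,2}$. The terms $(\Delta_g-\Delta)w$ and $R_gw$ are
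$O(\delta^2\sigma)$, by \eqref{eq:taylor} and Hardy's inequality. The term
$\chi\cN$ is $o(\sigma)$, by \eqref{eq:nonlinear} and Sobolev's inequality.
Also $F$ is $O(\eta^2)$, and $E$ is $O(R^{-\alpha})=o(\eta)$. By
\eqref{eq:correction} and \eqref{eq:linear-error}, it follows that
$\cA(w-\psi)$ is $o(\sigma)$. A subsequence of $(w-\psi)/\sigma$ therefore
converges strongly in $\mathcal D^{1,2}$ to an element of $\ker\cA$.

On $B_2$ we have $|R_g|+|S_1(\hat h)|\le C(|H|_R+\eps^{d+1})\le C\eta$. Thus
$|\Delta_gw|\le C(|w|+\eta)$ and $|\Delta\psi|\le C(|\psi|+\eta)$ there, and
the convergence also holds in $C^1(B_1)$. By \eqref{eq:normalization} and
\eqref{eq:phi}, $|w(0)|+|\nabla w(0)|\le C\eta^2$. Since $\psi$ has no
harmonics of degree zero or one, $\psi(0)=0$ and $\nabla\psi(0)=0$. The limit
is therefore zero. As $\|\nabla\psi\|_2\le C\eta$, we obtain
$\sigma\le C\eta$ and
\begin{equation}\label{eq:identify}
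 \|\nabla(w-\psi)\|_2=o(\eta).
\end{equation}

\emph{Step 3. The dilation balance.}
Multiply \eqref{eq:w} by $Z$ and integrate. The left side vanishes, because
$w$ has compact support and $-\Delta_gZ=f'(U)Z$. Hence
\begin{equation}\label{eq:balance}
 c_n\int\chi R_gUZ+c_n\int R_gwZ-\int\chi\cN Z-\int FZ=O(R^{2-n}).
\end{equation}
The function $S_1(h)$ has zero spherical means. Thus \eqref{eq:curvature},
\eqref{eq:taylor} and \eqref{eq:metric-error} give
\[
 \int\chi R_gUZ=\int S_2(\hat h)UZ+o(\eta^2).
\]
By \eqref{eq:linear-error}, \eqref{eq:identify} and Hardy's inequality,
\[
 \int R_gwZ=\int S_1(\hat h)\psi Z+o(\eta^2).
\]
In the third integral, the region $r>R/4$ contributes $O(R^{-n})$. Using
\eqref{eq:nonlinear} and then \eqref{eq:identify}, we find
\[
 \int\chi\cN Z=\frac12\int f''(U)w^2Z+o(\eta^2)
             =\frac12\int f''(U)\psi^2Z+o(\eta^2).
\]
Insert these identities and \eqref{eq:phi} in \eqref{eq:balance}. The result is
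\[
 \cQ(\chi_RH)+c_K\varphi(0)=o(\eta^2).
\]
By \eqref{eq:coercive}, the left side is at least $c\eta^2>0$. This is a
contradiction.
\end{proof}

\subsection{Verification through dimension twenty-nine}

For $n\le5$ we have $\mathcal V=\{0\}$, so \eqref{eq:coercive} is trivial. Let
$n\ge6$, and put
\[
 t=\log r,\qquad \tau=\tanh t,\qquad
 \omega=r^{n-2}U^2=(2\cosh t)^{-2\alpha},\qquad N=n-1.
\]
A prime denotes $\partial_t$. Since $\omega'=-2\alpha\tau\omega$, the adjoint
of $\partial_t$ in $L^2(\omega\dd t)$ is
$\partial_t^*=-\partial_t+2\alpha\tau$.

We use the decomposition of trace-free symmetric tensors on $\Sph^{n-1}$ into
tensor harmonics \cite{RO}. For each $s\ge2$, put $\Lambda=s(s+n-2)$. There
are three spaces of harmonics of index $s$. The \emph{tensor} harmonics are
divergence free, and their Cartesian components are spherical harmonics of
degree $s$. The \emph{vector} harmonics are symmetrized derivatives of
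divergence-free tangent fields whose components are spherical harmonics of
degree $s$. The \emph{scalar} harmonics are trace-free Hessians of spherical
harmonics of degree $s$. These spaces are pairwise inequivalent irreducible
representations of $O(n)$. For a harmonic $T$ of unit $L^2$ norm, one has
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
 &\|\nabla T\|_2^2&\|\diver T\|_2^2&\|\diver\diver T\|_2^2\\\hline
 \text{tensor}&\Lambda-2&0&0\\
 \text{vector}&\Lambda-N-2&(\Lambda-N)/2&0\\
 \text{scalar}&\Lambda-2N&2\alpha(\Lambda-N)/N&2\alpha\Lambda(\Lambda-N)/N
\end{array}
\end{equation}
We extend the Cartesian components of $T$ with homogeneity zero. In an
orthonormal basis of harmonics, $\cQ(\sum_ia_i(t)T_i)=\sum_i\cQ(a_i(t)T_i)$.

\begin{lemma}\label{lem:sectors}
Let $n\ge6$ and $h=a(t)T$, with $\|h\|<\infty$. Then
\begin{equation}\label{eq:density}
 \cQ(h)=\frac{\alpha c_n}4\int_\R e_h\,\tau\omega\dd t,\qquad
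 e_h=\begin{cases}
 a'^2+\Lambda a^2&\text{for tensor type},\\
 a'^2&\text{for vector type},\\
 (a'-y)^2+\Lambda^{-1}(y'-\beta a)^2&\text{for scalar type}.
 \end{cases}
\end{equation}
Here $\beta=\Lambda/N$, and $y$ minimizes $\int e_h\omega\dd t$ in
$H^1(\omega\dd t)$.
\end{lemma}

\begin{proof}
Put $\cA_\lambda=-\Delta-f'(U_\lambda)$ and
\[
 \mathcal E_\lambda=\int(|\partial h|^2-2|\diver h|^2)U_\lambda^2
 +4c_n\int S_1(h)U_\lambda\,\cA_\lambda^{-1}\bigl(S_1(h)U_\lambda\bigr).
\]
The last term of $S_2(h)$ is the divergence of a field tangent to the spheres,
so it integrates to zero against radial functions. Differentiating in
$\lambda$ and comparing with \eqref{eq:form}, we get
$\cQ(h)=\frac{c_n}8\partial_\lambda\mathcal E_\lambda|_{\lambda=1}$.

It suffices to prove $\mathcal E_1=\int e_h\omega$. Indeed, scaling then gives
the same formula for $\mathcal E_\lambda$ with weight $\omega(t-\log\lambda)$.
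The derivative of this weight at $\lambda=1$ is $2\alpha\tau\omega$, and the
variation of the minimizer $y$ does not contribute.

We have $r^2|\partial h|^2=a'^2|T|^2+a^2(|\nabla T|^2+2|T|^2)$ and
$r\diver h=a\diver T$. By \eqref{eq:table}, the first integral in
$\mathcal E_1$ is $\int(a'^2+\gamma a^2)\omega$, where
$\gamma=\Lambda$, $0$, $\Lambda(2-N)/N$ for the three types. This settles the
tensor and vector types, for which $S_1(h)=0$.

For the scalar type, let $Y$ be a spherical harmonic of degree $s$. Then
\[
 \cA(U\phi(t)Y)=r^{-2}U(B\phi)Y,\qquad
 B=\partial_t^*\partial_t+\Lambda-n(1-\tau^2).
\]
With $(\cdot,\cdot)$ denoting the inner product of $L^2(\omega\dd t)$, it
follows that
\begin{equation}\label{eq:scalar-energy}
 \mathcal E_1=(a',a')+\frac{\Lambda(2-N)}N(a,a)
       +\frac{4\alpha^2}{N^2}\Lambda(\Lambda-N)(a,B^{-1}a).
\end{equation}
Let $D=\partial_t+\tau$ and $z=\Lambda-N>0$. Direct calculation gives
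\[
 B=D^*D+z,\qquad \partial_t^*\partial_t+\Lambda=DD^*+z,\qquad
 a'+N^{-1}\partial_t^*a=\frac{2\alpha}NDa.
\]
The minimizer $y$ therefore solves
\begin{equation}\label{eq:y}
 (\partial_t^*\partial_t+\Lambda)y=\frac{2\alpha\Lambda}N(a'+\tau a),
\end{equation}
and the minimum is
\[
 (a',a')+\frac\Lambda{N^2}(a,a)
 -\frac{4\alpha^2\Lambda}{N^2}\bigl(Da,(DD^*+z)^{-1}Da\bigr).
\]
Now $D^*(DD^*+z)^{-1}D=1-zB^{-1}$ and $1-4\alpha^2=N(2-N)$. Hence this minimum
equals \eqref{eq:scalar-energy}.
\end{proof}

For integers $s\le\ell$ of the same parity, let
$\cP_{s,\ell}=\Span\{r^s,r^{s+2},\ldots,r^\ell\}$. The following facts are
proved in Appendix~\ref{app:forms}.

\begin{lemma}\label{lem:radial}
Let $6\le n\le29$, $\ell<\alpha$ and $\ell\le d$. The following forms are
positive definite:
\begin{enumerate}
\item $\int a^2\tau\omega$ on $\cP_{s,\ell}$, for $s\ge3$;
\item $\int a^2(1-\tau^2)\tau\omega$ on $(1+r^2)\cP_{2,\ell-2}$;
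\item $\int(a'^2+2na^2)\tau\omega$ on $\cP_{2,\ell}$.
\end{enumerate}
On the other hand, the form in \textup{(iii)} takes a negative value on
$\cP_{2,8}$ for $25\le n\le29$, and on $\cP_{2,6}$ for every $n\ge30$.
\end{lemma}

\begin{proposition}\label{prop:coercive}
The inequality \eqref{eq:coercive} holds for $6\le n\le29$.
\end{proposition}

\begin{proof}
\emph{Step 1. The degrees in each component.}
Normalized polynomial tensors of degree $j$ form an $O(n)$-invariant space.
Hence each component $r^jT$ of such a tensor is again polynomial. For tensor
type this forces $j\in s+2\mathbb N_0$. For vector type, its divergence is
polynomial, so $j\in s+1+2\mathbb N_0$. For scalar type, its double divergence
is polynomial, so $j\in s+2+2\mathbb N_0$.

\emph{Step 2. Degrees below $\alpha$.}
Let $aT\in\mathcal V$ be nonzero, with degree $\ell<\alpha$. We claim that
$\cQ(aT)>0$. For tensor type with $s=2$, this is Lemma~\ref{lem:radial}(iii).
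For the other tensor types and all vector types, apply
Lemma~\ref{lem:radial}(i) to $a$ and $a'$.

For scalar type, $a\in\cP_{s+2,\ell}$. Since $\beta\le s^2$, the function
$a''-\beta a$ is a nonzero element of the same space. We have
\begin{align*}
 \partial_t^*\bigl((1+r^2)r^j\bigr)
   &=-(j+2\alpha)r^j+(2\alpha-2-j)r^{j+2},\\
 (\partial_t\partial_t^*+\Lambda)\bigl((1+r^2)r^j\bigr)
   &=\bigl(\Lambda-j(j+2\alpha)\bigr)r^j
     +\bigl(\Lambda+(j+2)(2\alpha-2-j)\bigr)r^{j+2}.
\end{align*}
In the second line, the first coefficient vanishes for $j=s$, and the second
is positive for $j\le\ell-2$. Solving a triangular system, we find a nonzero
$\phi\in(1+r^2)\cP_{s,\ell-2}$ with
$(\partial_t\partial_t^*+\Lambda)\phi=a''-\beta a$. Put
$y=a'-\partial_t^*\phi$. Then $y'-\beta a=\Lambda\phi$, so $y$ solves
\eqref{eq:y} and
\[
 e_h=(\partial_t^*\phi)^2+\Lambda\phi^2.
\]
Both $\phi$ and $\partial_t^*\phi$ lie in $\cP_{s,\ell}$. For $s\ge3$, the
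claim follows from Lemma~\ref{lem:radial}(i). For $s=2$, integration by parts
gives
\[
 \int e_h\tau\omega=\int(\phi'^2+2n\phi^2)\tau\omega
        +4\alpha\int\phi^2(1-\tau^2)\tau\omega,
\]
which is positive by (ii) and (iii).

For degrees below $\alpha$, we have $\|\chi_RH-H\|=o(|H|_R)$ as $R\to\infty$.
Finite dimensionality now gives \eqref{eq:coercive} when $H_\alpha$ is absent.

\emph{Step 3. The degree $\alpha$.}
Put $a_R=\chi_Rr^\alpha/\sqrt{\log R}$. The tensors $a_RT$ are bounded in
$\|\cdot\|$ and converge weakly to zero. Their pairings under $\cQ$ with the
cut-off tensors of lower degree thus tend to zero. It remains to show that
$\cQ(a_RT)$ has a positive limit.

We have $(a_R,a_R)\to1$, while $a_R'-\alpha a_R$, $a_R''-\alpha^2a_R$ and
$(1-\tau)a_R$ tend to zero in $L^2(\omega\dd t)$. Hence $\int e_h\tau\omega$
tends to $\alpha^2+\Lambda$ for tensor type and to $\alpha^2$ for vector type.
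For scalar type, \eqref{eq:y} gives $y-qa_R\to0$ in $H^1(\omega\dd t)$, where
$q=2\alpha(\alpha+1)\Lambda/(N(\alpha^2+\Lambda))$. The limit is then
\[
 (\alpha-q)^2+\Lambda^{-1}(\alpha q-\beta)^2.
\]
It is positive because $\beta\le s^2<\alpha^2$.
\end{proof}

Propositions~\ref{prop:criterion} and \ref{prop:coercive} prove
Theorem~\ref{thm:singular}.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Taking $\Sigma=\varnothing$ gives
$\iota\le\sup_{B_1}u\le C(1+\iota^{-1/\theta_n})$. Thus $\iota\le C$, and
\eqref{eq:harnack} follows. For $A>c_n\sup|R_g|$, we have
$(-\Delta_g+A)u\ge f(u)$. The Dirichlet Green function of $-\Delta_g+A$ on
$B_{5/2}$ has a universal positive lower bound on $B_2\times B_1$. Hence
$\int_{B_1}u^p\le C\iota$. For $n\le24$, it follows that
$\int_{B_1}u^{p+1}\le C\iota\sup_{B_1}u\le C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
The conformal factor of a complete metric of nonnegative scalar curvature on
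$M\setminus\Sigma$ tends to infinity at $\Sigma$ \cite[Lemma 3.1]{MaQing}.
Extended by $+\infty$ on $\Sigma$, the function $u$ is therefore superharmonic
for $-\Delta_g+A$ when $A$ is large. So $\Sigma$ is polar and has zero
capacity. Multiply $u$ by a constant to obtain \eqref{eq:main}, and apply
Theorem~\ref{thm:singular} in finitely many charts.
\end{proof}

\section{Sharpness of the exponents and dimension ranges}\label{sec:sharp}

In this section $n\ge25$, so $p<2$. Put $d_*=8$ for $n\le29$ and $d_*=6$ for
$n\ge30$. In both cases $d_*<\alpha$. We first construct one concentrated
solution by a small change of the metric, and then combine infinitely many
such changes.

\subsection{A bubble on a prescribed background}

Write $Z_0=Z$ and $Z_i=\partial_iU$ for $1\le i\le n$. The first tensor in the
next lemma balances the dilation equation. The others balance the translation
equations.

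\begin{lemma}\label{lem:tensors}
There are normalized divergence-free polynomial tensors $H$ and $H^\xi$,
$\xi\in\R^n$, with the following properties. The tensor $H$ is even, has
degrees between $2$ and $d_*$, and satisfies $\cQ(H)=-c_*$. The tensor $H^\xi$
is homogeneous of degree three and linear in $\xi$. The matrix $\mathsf M$
defined by
\[
 (\mathsf M\xi)_i=-\frac{c_n}2\int_{\R^n}(\partial H:\partial H^\xi)\,UZ_i,
 \qquad 1\le i\le n,
\]
is invertible.
\end{lemma}

\begin{proof}
Put $z_1=x_1+\mathrm ix_2$, $z_2=x_3+\mathrm ix_4$ and
$\Theta=z_1\dd z_2-z_2\dd z_1$. Define
\[
 l_\xi=(\xi_1-\mathrm i\xi_2)z_1+(\xi_3-\mathrm i\xi_4)z_2+\sum_{i\ge5}\xi_ix_i,
 \qquad T=\Real(\Theta\otimes\Theta),\qquad
 H^\xi=\Real(l_\xi\,\Theta\otimes\Theta).
\]
The form $\Theta$ is isotropic, divergence free, and annihilates $x$. Its dual
vector field annihilates $z_1,z_2,x_5,\ldots,x_n$. Hence $T$ and $H^\xi$ are
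normalized and divergence free, with harmonic components of degrees two and
three. Moreover,
\[
 T:H^\xi=\tfrac12(\xi\cdot x)|\Theta|^4.
\]
Take $H=a(t)r^{-2}T$ with $a\in\cP_{2,d_*}$. For spherical harmonics $Y_j$ of
degree $j$, integration by parts gives
$\int Y_1\nabla Y_2\cdot\nabla Y_3=(2n+2)\int Y_1Y_2Y_3$. Consequently
\[
 \xi\cdot\mathsf M\xi=-\frac{c_n}4J(a)\int_{\Sph^{n-1}}(\xi\cdot x)^2|\Theta|^4,
 \qquad J(a)=\int_0^\infty\bigl(3a'+(2n+2)a\bigr)U\,\partial_rU\,r^n\dd r.
\]
The linear functional $J$ is nonzero, since $J(r^2)<0$. By
Lemmas~\ref{lem:sectors} and \ref{lem:radial}, the set of $a$ with $\cQ(H)<0$
is open and nonempty. Choose $a$ in this set with $J(a)\ne0$, and multiply it
by a constant.
\end{proof}

\begin{proposition}\label{prop:insertion}
There are $c_0,c_1>0$, depending only on $n$, with the following property. Let
$g_0$ be a smooth metric on $\overline{B_3}$ at $C^2$ distance less than $c_0$
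from the Euclidean metric, and Euclidean on a ball
$B_{2\rho}(x_0)\subset B_1$. Let $\mu=\mu(\eps)\in(0,c_0]$ satisfy
\begin{equation}\label{eq:mu}
 \eps^\alpha=o(\mu),\qquad \mu=o(\eps^{2d_*-\alpha})\qquad\text{as }\eps\to0.
\end{equation}
Then there are smooth metrics $g_\eps\to g_0$ in $C^\infty$, equal to $g_0$
outside $B_{2\rho}(x_0)$, and, for small $\eps$, smooth solutions $u_\eps$ of
\eqref{eq:main} for $g_\eps$ on $\overline{B_3}$, with
\[
 \inf_{B_3}u_\eps>\mu/4,\qquad \sup_{B_1}u_\eps>c_1\eps^{-\alpha}.
\]
\end{proposition}

\begin{proof}
Center the coordinates at $x_0$, and denote the translated ball $B_3$ by
$\Omega$. Put $\eta^2=\mu\eps^\alpha$. By \eqref{eq:mu},
$\eps^\alpha=o(\eta)$ and $\eta=o(\eps^{d_*})$. The parameters will be
\[
 b=(b_0,\xi)\in[\tfrac12,2]\times[-t_0,t_0]^n,\qquad H_b=b_0H+H^\xi,
\]
where $t_0$ is small and fixed. All estimates are uniform in $b$.

\emph{Step 1. The metric and the approximate solution.}
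Let $\zeta$ be a radial cutoff, equal to one on $B_{\rho/2}$ and supported in
$B_\rho$. Replace $g_0$ on $B_{2\rho}$ by
\[
 g=e^h,\qquad h(x)=\eta\,\zeta(x/2)H_b(x/\eps).
\]
Then $\|h\|_{C^j}\le C_j\eta\eps^{-d_*}\to0$ for every $j$. Since $h$ is
divergence free, \eqref{eq:curvature} reads
\begin{equation}\label{eq:curvature-example}
 R_g=-\tfrac14|\partial h|^2+O(r^{-2}\jet h^3)\quad\text{on }B_\rho.
\end{equation}
For small $c_0$, the contraction principle in $W^{2,q}$, $q>n$, gives a
solution $\bar u$, continuous in $b$, of
\[
 -L_g\bar u=f(\bar u)\ \text{in }\Omega,\qquad
 \bar u=\mu\ \text{on }\partial\Omega,\qquad
 \|\bar u/\mu-1\|_{C^1}\le\tfrac12.
\]
Set $V=\bar u+\zeta U_\eps$. Its residual is
\begin{equation}\label{eq:residual}
 \mathcal R=-L_gV-f(V)=c_nR_g\zeta U_\eps-I+E,\qquad
 I=f(V)-f(\bar u)-f(\zeta U_\eps),
\end{equation}
where $E=O(\eps^\alpha)$ is supported in $\rho/2\le r\le\rho$. Since $p<2$,
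\begin{equation}\label{eq:interaction}
 |I|+\zeta U_\eps|f'(V)-f'(\zeta U_\eps)|
 \le C\min(\mu U_\eps^{p-1},\mu^{p-1}U_\eps)\le C(\mu U_\eps)^{p/2}.
\end{equation}
The last function has $L^{2n/(n+2)}(\Omega)$ norm
$O(\eta^p|\log\eps|)=o(\eta)$. Also,
\[
 \|r^{-1}\jet hU_\eps\|_{L^2(B_\rho)}\le\eta\|H_b\|,\qquad
 \|rR_g\zeta U_\eps\|_2\le C\eta\sup\jet h=o(\eta).
\]
Let $\mathcal L=-L_g-f'(V)$ and
$Z_{i,\eps}=\zeta\eps^{-\alpha}Z_i(\cdot/\eps)$. These bounds and
$\cA Z_i=0$ give
\begin{equation}\label{eq:dual}
 \|\mathcal R\|_{H^{-1}}=o(\eta),\qquad
 \|\mathcal LZ_{i,\eps}\|_{H^{-1}}=O(\eta).
\end{equation}

\emph{Step 2. The projected equation.}
Let $X_\eps$ be the orthogonal complement of the functions $Z_{i,\eps}$ in
$H^1_0(\Omega)$, for the Dirichlet inner product. The bilinear form of
$-\Delta-f'(U_\eps)$ is uniformly nondegenerate on $X_\eps$. Otherwise,
rescaled approximate null vectors of unit norm would converge weakly to an
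element of $\ker\cA$ orthogonal to $\ker\cA$, hence to zero. Compactness of
the potential term would then contradict their normalization.

For small $c_0$ and $\eps$, the form of $\mathcal L$ is a small perturbation of
this one, so it is also uniformly nondegenerate on $X_\eps$. The remainder
$\cN(w)=f(V+w)-f(V)-f'(V)w$ has Lipschitz constant $O(\varsigma^{p-1})$ from the
ball of radius $\varsigma$ in $H^1_0$ to $H^{-1}$. By \eqref{eq:dual} and the
contraction principle, there is $w\in X_\eps$, continuous in $b$, such that
$\|\nabla w\|_2=o(\eta)$ and, for $u=V+w$, the functional $-L_gu-f(u)$
vanishes on $X_\eps$.

\emph{Step 3. The remaining equations.}
The function $u$ is a weak solution if all the numbers
\[
 \Psi_i(b)=\eta^{-2}\int\bigl(\mathcal R+\mathcal Lw-\cN(w)\bigr)Z_{i,\eps}\dd x,
 \qquad 0\le i\le n,
\]
vanish. The term $\mathcal Lw$ contributes $o(1)$ by \eqref{eq:dual}. So does
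$\cN(w)$, because $|\cN(w)|\le CV^{p-2}w^2$ and $|Z_{i,\eps}|\le CV$. In
\eqref{eq:residual}, the term $E$ contributes
$O(\eps^{2\alpha}\eta^{-2})=o(1)$.

Put $\sigma=\bar u(0)/\mu\in[\frac12,\frac32]$. After rescaling by $\eps$, the
background becomes $\eta^2(\sigma+o(1))$ on compact sets. The function
$\eta^{-2}I$ becomes $\sigma f'(U)+o(1)$ there, and is bounded everywhere by
$CU^{p-1}$, by \eqref{eq:interaction}. Dominated convergence and
\eqref{eq:curvature-example} give
\[
 \Psi_i(b)=-\frac{c_n}4\int_{\R^n}|\partial H_b|^2UZ_i
           -\sigma\int_{\R^n}f'(U)Z_i+o(1).
\]
The last integral is $-c_*$ for $i=0$ and zero otherwise. By parity and
Lemma~\ref{lem:tensors},
\[
 \Psi_0=c_*(\sigma-b_0^2)+\cQ(H^\xi)+o(1),\qquad
 \mathsf M^{-1}(\Psi_1,\ldots,\Psi_n)=b_0\xi+o(1).
\]
Choose $t_0$ so that $|\cQ(H^\xi)|\le c_*/8$. For small $\eps$, the function
$\Psi_0$ is positive on $b_0=\frac12$ and negative on $b_0=2$. Each of the
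other $n$ components has opposite signs on the corresponding pair of faces.
The Poincar\'e--Miranda theorem gives a common zero $b$.

For this $b$, the function $u$ solves $-L_gu=f(u)$ with boundary value $\mu$.
The minimum principle gives $u\ge\mu/2$ when $c_0$ is small. Standard
regularity for the critical equation makes $u$ smooth on $\overline\Omega$.
Since $\|\nabla w\|_2\to0$, we have $\int_{B_\eps}u^{p+1}\ge c(n)>0$. This
gives the lower bound for $\sup u$.
\end{proof}

\subsection{Passage to a single metric}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We first note that local solutions persist. Let $u>0$ be a smooth solution on
$\overline{B_3}$. The operator
\[
 L_g+f'(u):C^{2,1/2}(\overline{B_3})\longrightarrow C^{1/2}(\overline{B_3}),
\]
with no boundary condition, is onto. Indeed, by the Fredholm alternative, a
functional annihilating its range is integration against a solution of the
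homogeneous Dirichlet problem. Testing with arbitrary boundary values shows
that this solution also has zero normal derivative, so it vanishes by unique
continuation. Adding finitely many boundary values to the Dirichlet problem
thus gives a bounded right inverse. By the implicit function theorem, every
smooth metric sufficiently $C^3$-close to $g$ has a positive solution
uniformly close to $u$.

For $n\ge30$, take $\mu=c_0$. Then \eqref{eq:mu} holds, since
$\alpha>12=2d_*$. For $25\le n\le29$, note that $16-\alpha=\alpha\theta_n>0$
and $2\alpha>16$. Take $\mu=\varsigma(\eps)\eps^{16-\alpha}$, where
$\varsigma(\eps)\to0$ so slowly that
\[
 \eps^{2\alpha-16}=o(\varsigma),\qquad
 \varsigma(\eps)\,\eps^{\alpha\theta_n}\Phi(c_1\eps^{-\alpha})\to\infty.
\]
Then \eqref{eq:mu} holds, and $\mu\,\Phi(c_1\eps^{-\alpha})\to\infty$.

Choose pairwise disjoint balls $B_{2\rho_j}(x_j)\subset B_1$, $j\ge1$. Start
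from the Euclidean metric, and apply Proposition~\ref{prop:insertion} in these
balls successively. At stage $j$ we obtain a metric $g_j$ and a solution with
\begin{equation}\label{eq:stage}
 \inf_{B_3}u>\mu(\eps_j)/4,\qquad \sup_{B_1}u>c_1\eps_j^{-\alpha}.
\end{equation}
By persistence, there is $t_j>0$ such that every smooth metric within $C^3$
distance $t_j$ of $g_j$ has a solution satisfying \eqref{eq:stage}. We choose
$\eps_j<1/j$ so small that
\[
 \|g_j-g_{j-1}\|_{C^{j+3}}\le2^{-j}\min(c_0/2,t_1,\ldots,t_{j-1}).
\]
Then the induction continues, and $g_j$ converges smoothly to a metric $g$ with
$\|g-g_j\|_{C^3}<t_j$ for every $j$. For this single metric and every $j$,
there is a solution $u_j$ satisfying \eqref{eq:stage}. Both assertions follow.
\end{proof}

\appendix
\section{Radial quadratic forms}\label{app:forms}

This appendix proves Lemma~\ref{lem:radial}. Since positivity passes to
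subspaces, we may take $s\in\{3,4\}$ in (i), and take $\ell$ to be the largest
admissible integer of its parity. Thus $\ell\le10$ and $0<\alpha-\ell\le2$ for
$n\le24$, while $\ell\in\{6,7\}$ and $\alpha\le27/2$ for $25\le n\le29$.

\subsection{The forms without derivatives}

Use $\tau\in(-1,1)$ as the variable. Then $r^2=(1+\tau)/(1-\tau)$, and
$\omega\dd t$ is a constant multiple of $(1-\tau^2)^{\alpha-1}\dd\tau$. Write
$a=(1+\tau)^{s/2}(1-\tau)^{-\ell/2}q(\tau)$, with $s=2$ in (ii). Both forms
become positive multiples of
\begin{equation}\label{eq:jacobi-form}
 \int_{-1}^1\tau\,q(\tau)^2(1-\tau)^b(1+\tau)^{b+\sigma}\dd\tau,
 \qquad\deg q<m,
\end{equation}
where
\[
 (b,\sigma,m)=\Bigl(\alpha-1-\ell,\ s+\ell,\ \tfrac{\ell-s}2+1\Bigr)
 \ \text{in (i)},\qquad
 (b,\sigma,m)=\Bigl(\alpha-\ell,\ \ell+2,\ \tfrac\ell2-1\Bigr)\ \text{in (ii)}.
\]
In every case $b>-1$ and $\sigma\ge2m+4$. Moreover, either $m\le3$ and
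$b\le15/2$, or $m=4$ and $b\le2$.

In the orthonormal Jacobi basis, the leading $i\times i$ block of
\eqref{eq:jacobi-form} has the monic Jacobi polynomial of degree $i$ as its
characteristic polynomial. Its determinant therefore has the sign of
$\pi_i=(-2)^iP_i^{(b,b+\sigma)}(0)$. By \cite[(4.3.2)]{Szego}, $\pi_i$ is the
coefficient of $z^i$ in $(1-z^2)^{b+i}(1+z)^\sigma$. Hence
\begin{align*}
 \pi_1&=\sigma,\qquad \pi_2=\binom\sigma2-b-2,\qquad
 \pi_3=\sigma\Bigl(\frac{(\sigma-1)(\sigma-2)}6-b-3\Bigr),\\
 \pi_4&=\binom\sigma2\Bigl(\frac{(\sigma-2)(\sigma-3)}{12}-b-4\Bigr)
        +\binom{b+4}2.
\end{align*}
For $i\le m$ we have $\sigma\ge2i+4$, and the bounds on $b$ give $\pi_i>0$.
This proves (i) and (ii).

\subsection{The form that determines the thresholds}

Put $y=r^2$ and $a=yq(y)$, where $\deg q<\ell/2$. The identities below require
only $\ell<\alpha$, and hold in every dimension. Integration by parts gives
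\[
 \int(a'^2+2na^2)\omega\dd t=2\mathcal G(q,q),\qquad
 \mathcal G(q,q)=\int_0^\infty\bigl(y(1+y)q_y^2+2\alpha q^2\bigr)\varrho\dd y,
\]
where $\varrho=y^{\alpha+2}(1+y)^{-2\alpha-1}$. Since
$2\alpha\tau\omega=-\omega'$ and $a'=2y(q+yq_y)$, the form in (iii) is a
positive multiple of
\[
 \mathcal M(q)=2\mathcal G(q,q+yq_y).
\]

Let $p_k$, $0\le k<\ell/2$, be the orthonormal polynomials for
$\varrho\dd y$. The symmetric operator associated with $\mathcal G$ preserves
polynomials of each degree. Comparing leading coefficients gives
\[
 \mathcal G(p_j,p_k)=e_k\delta_{jk},\qquad e_k=(k+2)(\alpha-k)>0.
\]
Put $u_k=p_k(-1)$ and $v_k=(2\alpha+1)\int p_k(1+y)^{-1}\varrho\dd y$. For
$j\le k$, integration by parts and orthogonality yield
\[
 \int y(p_jp_k)_y\,\varrho
 =\int p_jp_k\Bigl(\alpha-2-\frac{2\alpha+1}{1+y}\Bigr)\varrho
 =(\alpha-2)\delta_{jk}-u_jv_k.
\]
Hence $u_kv_k=\alpha-2-2k$, and the matrix of $\mathcal M$ is
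\[
 \mathcal M_{kk}=2(k+1)e_k,\qquad
 \mathcal M_{jk}=-e_ju_jv_k\quad\text{for }j<k.
\]
By Rodrigues' formula, $p_k$ is a multiple of
$\varrho^{-1}\partial_y^k(y^k(1+y)^k\varrho)$. Euler's beta integral then
shows that, up to a factor independent of $k$,
\[
 v_k^2=k!\,(\alpha-2k-2)\,\Gamma(\alpha+k+3)\,\Gamma(\alpha-k-1)\,
        \Gamma(2\alpha+1-k).
\]

Write the pivots of $\mathcal M$ as $e_kz_k$. Eliminating the first $k$
variables subtracts $s_kv_iv_j$ from each remaining entry, where
\[
 s_0=0,\qquad e_kz_k=2(k+1)e_k-s_kv_k^2,\qquad
 s_{k+1}=s_k+\frac{(e_ku_k+s_kv_k)^2}{e_kz_k}.
\]
Thus $s_{k+1}v_k^2=e_k\bigl(\alpha^2/z_k-2(\alpha-k-1)\bigr)$. We obtain
$z_0=2$ and
\[
 z_{k+1}=2(k+2)-\frac{e_k}{e_{k+1}}\,
 \frac{(k+1)(\alpha+k+3)(\alpha-2k-4)}{(2\alpha-k)(\alpha-k-2)(\alpha-2k-2)}
 \Bigl(\frac{\alpha^2}{z_k}-2(\alpha-k-1)\Bigr).
\]
Four steps give
\[
 z_1=\frac{F_1}{6(\alpha-1)},\quad
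 z_2=\frac{12\alpha F_2}{(\alpha-2)F_1},\quad
 z_3=\frac{\alpha F_3}{10(\alpha-1)(\alpha-3)F_2},\quad
 z_4=\frac{10\alpha F_4}{(\alpha-4)F_3},
\]
where
\begin{align*}
 F_1&=-\alpha^2+25\alpha-12,&
 F_3&=\alpha^4-126\alpha^3+1751\alpha^2-5466\alpha+4680,\\
 F_2&=-\alpha^2+15\alpha-20,&
 F_4&=3\alpha^4-190\alpha^3+2585\alpha^2-10630\alpha+13272.
\end{align*}
The pivot $z_k$ occurs on $\cP_{2,\ell}$ exactly when $2k+2\le\ell$, which
requires $\alpha>2k+2$.

The concave polynomials $F_1$ and $F_2$ are positive on $[4,27/2]$; note that
$F_2(27/2)=1/4$. This proves (iii) when $\ell\le6$. The polynomial $F_3$ is
concave on $[8,27/2]$, and
\[
 F_3(8)=12600,\qquad F_3(11)=3360,\qquad F_3(23/2)=-11991/16.
\]
So $z_3>0$ for $8<\alpha\le11$, and $z_3<0$ for $23/2\le\alpha\le27/2$. The
case $\ell=10$ arises only for $n=23,24$, and
\[
 F_4(21/2)=50715/16,\qquad F_4(11)=160.
\]
This completes (iii), and gives a negative direction in $\cP_{2,8}$ for
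$25\le n\le29$.

Finally, let $n\ge30$. Then $\alpha\ge14$ and $F_2<0$. The roots of $F_1$ are
irrational, so either $z_1<0$, or $z_1>0$ and $z_2<0$. In both cases the form
takes a negative value on $\cP_{2,6}$. \qed

\end{document}
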